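# The Weinstein–Moser theorem near an arbitrary Morse–Bott minimum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a Hamiltonian attain a Morse–Bott minimum along a closed submanifold $M$. We prove that all low energy levels carry periodic orbits of uniformly bounded period if and only if $M$ is not coisotropic. This removes both the Chern class hypothesis and the hypothesis that $M$ be symplectic from the theorems of Ginzburg–Gürel and Usher. When $M$ is symplectic of codimension $2r$, we also prove the sharp lower bound $r\dim H_*(M;\mathbb Q)$ for the number of orbits in the nondegenerate case, with no condition on the Hessian. If $r\ge2$ and $\dim M>0$, then for a generic Hessian the number of orbits tends to infinity as the energy tends to zero.

## 1. Introduction

### Setting

Let $(P^{2n},\omega)$ be a symplectic manifold, let $K\colon P\to\mathbb R$ be smooth, and define $X_K$ by $\iota_{X_K}\omega=dK$. Throughout, $K$ has a **Morse–Bott minimum** along a closed connected submanifold $M$. This means that $K$ and $dK$ vanish on $M$, and that at each $x\in M$ the Hessian $Q_x$ is positive semidefinite with kernel $T_xM$. We replace $P$ by a small tubular neighbourhood of $M$, on which $K$ is comparable to $\operatorname{dist}(\cdot,M)^2$.

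Let $\operatorname{Per}(\rho,\tau)$ be the number of geometrically distinct periodic orbits on $\{K=\rho\}$ with minimal period at most $\tau$. For fixed $\tau$ these orbits have length $O(\sqrt\rho)$, so they are contractible near $M$ when $\rho$ is small. Put
$$\operatorname{Per}(K)=\sup_\tau\ \liminf_{\rho\to0^+}\operatorname{Per}(\rho,\tau).$$
Thus $\operatorname{Per}(K)\ge k$ means that *every* sufficiently low level carries $k$ distinct contractible orbits of uniformly bounded period.

The nonzero eigenvalues of the linearization of $X_K$ at $x\in M$ have the form $\pm i\lambda_j(x)$, with **frequencies** $\lambda_1(x)\ge\dots\ge\lambda_{r(x)}(x)>0$; see §2.1. Set $\lambda_j(x)=0$ for $j>r(x)$, and
$$\lambda_*=\max_M\lambda_1,\qquad \Lambda=\sum_j\lambda_j,\qquad \Lambda_*=\max_M\Lambda .$$
We have $\lambda_*=0$ exactly when $M$ is coisotropic. If $M$ is symplectic, then $r(x)\equiv r=\frac12\operatorname{codim}M$.

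All (co)homology is rational. We write $\operatorname{SB}(M)=\dim H_*(M)$, and $\operatorname{CL}(M)$ for the largest number of classes of positive degree with nonzero cup product.

### Previous results

*Existence.* If $M$ is a point, then $\operatorname{Per}(K)\ge n$ by Weinstein [We1] and Moser [Mo]. The generalized Weinstein–Moser conjecture [Gi] predicts a periodic orbit on every low level whenever $M$ is symplectic. For symplectic $M$, the inequality $\operatorname{Per}(K)\ge1$ was proved:

- by Ginzburg and Gürel [GG], if $c_1(TP)=0$ and $M$ is spherically rational, or if $c_1(TP)$ is a nonzero multiple of $[\omega]$;
- by Usher [Us], if $c_1(TP)$ is torsion near $M$.

It is also known in codimension two, and under Kerman's resonance conditions described below. Without such hypotheses, orbits were known on a sequence of levels [GK2], and on almost all low levels by work of Macarini and Lu (see [Us, §1]).

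The *magnetic case* is $P=T^*M$ with the symplectic form twisted by a closed 2-form $\sigma$, and $K=\frac12|p|^2$. Here Assenza [As] treated nowhere vanishing $\sigma$. Recently Assenza, Benedetti and Macarini [ABM] treated every $\sigma\not\equiv0$, obtaining orbits of period at most $2\pi/\lambda_*+o(1)$ near the maximum set of $\lambda_1$. Their proofs use the Lagrangian action and magnetic curvature, and are specific to magnetic systems.

*Multiplicity.* For symplectic $M$, Kerman [Ke] obtained $q\operatorname{CL}(M)+r$ orbits, assuming that each relation $\lambda_i=k\lambda_j$, $k\in\mathbb N$, holds everywhere or nowhere on $M$. Here $q$ is the number of resonance classes. Assuming $\lambda_1\equiv\dots\equiv\lambda_r$, Ginzburg and Kerman [GK1, §2] proved a Betti number bound for nondegenerate orbits, and conjectured the stronger bound $r\operatorname{SB}(M)$.

### New results

**Theorem A.** *If $M$ is not coisotropic, there are $\rho_0,c>0$ with the following property. For every $\rho\in(0,\rho_0)$, the level $\{K=\rho\}$ carries a periodic orbit whose minimal period $\tau_\rho$ satisfies*
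$$|\tau_\rho-2\pi/\lambda_*|\le c\rho .$$
*The orbit lies within distance $c\sqrt\rho$ of a point $x\in M$ with $\lambda_1(x)\ge\lambda_*-c\rho$.*

*Conversely, if $M$ is coisotropic, then for every $\tau$ we have $\operatorname{Per}(\rho,\tau)=0$ for all small $\rho$.*

This proves the existence statement of the generalized Weinstein–Moser conjecture. It contains the main theorems of [GG] and [Us], and the result of [ABM] at the global maximum on a closed manifold.

A closed orbit, possibly multiply covered, is *nondegenerate* if its linearized return map within the energy level does not have the eigenvalue $1$.

**Theorem B.** *Suppose $r(x)\equiv r\ge1$, as holds when $M$ is symplectic of codimension $2r$. There are $\tau,\rho_0>0$ such that, for every $\rho\in(0,\rho_0)$ for which all closed orbits of period at most $\tau$ on $\{K=\rho\}$ are nondegenerate,*
$$\operatorname{Per}(\rho,\tau)\ge r\operatorname{SB}(M).$$

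This is the bound conjectured in [GK1], but the frequencies may now cross and pass through resonances arbitrarily. The bound is sharp (§5).

For possibly degenerate orbits we need a definition. Suppose $r(x)\equiv r$. Take a nonempty $J\subset\{1,\dots,r\}$ and positive integers $(k_j)_{j\in J}$, and let $I_x$ be the smallest interval containing the numbers $\lambda_j(x)/k_j$, $j\in J$. We call these data a **band** if, for all $x\in M$, $1\le i\le r$ and $k\in\mathbb N$,
$$\lambda_i(x)/k\in I_x\quad\Longrightarrow\quad i\in J\ \text{ and }\ k=k_i .$$

**Theorem C.** *Suppose $M$ is not coisotropic.*

1. *We have $\operatorname{Per}(K)\ge\Lambda_*/\lambda_*$.*
2. *If $r(x)$ is constant and there are bands with pairwise disjoint index sets $J_1,\dots,J_q$, then $\operatorname{Per}(K)\ge q\operatorname{CL}(M)+\sum_i|J_i|$.*

*In particular, $\operatorname{Per}(K)\ge2$ whenever $M$ is symplectic and $n\ge2$.*

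The exact resonances used in [Ke] correspond to bands in which every $I_x$ is a point. Being a band is an open condition on the Hessian. For example, the pointwise inequality $\lambda_1<2\lambda_r$ gives $\operatorname{CL}(M)+r$ orbits.

**Theorem D.** *Suppose $M$ is not coisotropic and the following condition holds.*

> (G) *At every $x$ with $\Lambda(x)=\Lambda_*$, the positive frequencies have pairwise irrational ratios, and each has nonzero differential.*

*Then $\operatorname{Per}(K)=\infty$.*

*If $M$ is symplectic, $\dim M>0$ and $r\ge2$, then (G) holds for a dense $G_\delta$ set of normal Hessians in the $C^\infty$ topology. Moreover, for each $k$ there is an open dense set of Hessians such that $\operatorname{Per}(K)\ge k$ for every $K$ with such a Hessian.*

The differentials in (G) exist because simple eigenvalues vary smoothly. In the magnetic case the normal Hessian is the dual metric. So for any symplectic magnetic field in dimension at least four and a generic metric, the number of contractible closed magnetic geodesics of energy $\rho$ tends to infinity as $\rho\to0$.

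We do not prove the bound $\operatorname{CL}(M)+r$ for *every* Hessian when the orbits are degenerate. Theorems C and D give it under a band hypothesis and for an open dense set of Hessians.

### Method

We reduce the free-period action functional to a circle-invariant function on a finite-dimensional sphere bundle over $M$. Such reductions go back to [Mo, We2, FR], and a bundle of short loops over $M$ is used in [GK2]. Our reduction uses a partial form of Clarke's duality [Cl]. It requires neither that $M$ be symplectic nor that the limiting periodic orbits form a manifold.

The limiting function has a second circle symmetry. Localization for this symmetry, combined with Weinstein's device of passing to a common period [We1], lets us distinguish orbits from their iterates in Theorem B. The comparison of action and index in §7 is in the spirit of [EH].

## 2. The reduction

### 2.1 Linear algebra

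Let $L_x$ be the linearization of $X_K$ at $x\in M$, so that $\omega(L\xi,\eta)=Q(\xi,\eta)$. Its kernel is $TM$ and its image is $TM^\omega$.

Choose a splitting $TP|_M=TM\oplus N$, with projection $p$ onto $N$. Give $N$ the metric $\langle\cdot,\cdot\rangle=Q|_N$. Then
$$\omega(L\xi,\eta)=\langle p\xi,p\eta\rangle .\tag{1}$$
Put $Y=pL|_N$. For $\xi,\eta\in N$ we have $\langle Y\xi,\eta\rangle=\omega(L\eta,L\xi)$. Hence $Y$ is skew-adjoint, and its rank equals that of $\omega|_{TM^\omega}$. In particular, $Y\equiv0$ if and only if $M$ is coisotropic.

The nonzero eigenvalues of $L$ are those of $Y$. So the Hermitian endomorphism
$$A=-iY\quad\text{of }N\otimes\mathbb C$$
has nonzero eigenvalues $\pm\lambda_j$, and the $\lambda_j$ are continuous on $M$.

Let $S^1=\mathbb R/2\pi\mathbb Z$. All integrals over $S^1$, including $L^2$ products, use the measure $dt/2\pi$. Let $\mathcal H_x$ be the space of mean-zero $L^2$ loops in $N_x$, and let $\partial^{-1}$ denote the mean-zero primitive. The operator
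$$B_x=Y_x\partial^{-1}$$
is compact and self-adjoint on $\mathcal H_x$.

For $k\ge1$, identify the $k$-th Fourier mode with $N_x\otimes\mathbb C$ by $z\mapsto\sqrt2\operatorname{Re}(ze^{ikt})$. On this mode, time translation acts with weight $k$, and $B=A/k$. Thus the positive eigenvalues of $B_x$, counted with complex multiplicity, are the numbers $\lambda_j(x)/k$ with $j\le r(x)$.

Let $V_d\to M$ be the sum of the modes $1,\dots,d$. On its unit sphere bundle $S(V_d)$ define
$$b(w)=\langle Bw,w\rangle=\sum_{k=1}^d\frac1k\langle Aw_k,w_k\rangle .\tag{2}$$
Every critical point $w$ of $b$ is an eigenvector of $B$ with eigenvalue $b(w)$.

### 2.2 The action of short loops

There are charts $\phi_x$, from a ball of uniform radius in $T_xP$ into $P$, that depend smoothly on $x\in M$ and satisfy
$$\phi_x(0)=x,\qquad d\phi_x(0)=\mathrm{id},\qquad\phi_x^*\omega=\omega_x .$$
To obtain them, apply Moser's proof of Darboux's theorem to $\exp_x^*\omega$, using the radial primitive of $\exp_x^*\omega-\omega_x$. This primitive is smooth in $x$ and vanishes to second order at $0$.

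By Taylor's formula,
$$K_\varepsilon(x,\xi)=\varepsilon^{-2}K(\phi_x(\varepsilon\xi))$$
extends smoothly across $\varepsilon=0$, with $K_0(x,\xi)=\frac12|p\xi|^2$. Let $X_\varepsilon(x,\cdot)$ be its Hamiltonian vector field on $(T_xP,\omega_x)$. Then $X_0(x,\xi)=L_x\xi$.

Let $\mathcal X\to M$ be the Hilbert bundle with fibres
$$\mathcal X_x=\Big\{\xi\in H^1(S^1,T_xP):\ \textstyle\int\xi\in N_x\Big\}.$$
Near the zero section, define $\Gamma(x,\xi)=\phi_x\circ\xi\in H^1(S^1,P)$. Its derivative at $(x,0)$ is $(\delta x,\eta)\mapsto\delta x+\eta$, an isomorphism from $T_xM\oplus\mathcal X_x$ onto $H^1(S^1,T_xP)$. Also, $\Gamma$ is injective on the compact zero section. Hence $\Gamma$ is an $S^1$-equivariant diffeomorphism from some $\{\|\xi\|_{H^1}<\delta\}$ onto an **open** set of loops in $P$.

Cap each loop $\gamma=\Gamma(x,\xi)$ by the image $D_\gamma$ under $\phi_x$ of the cone over $\xi$. Set
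$$\mathcal A_\rho(\gamma,T)=-\frac1{2\pi}\int_{D_\gamma}\omega-T\Big(\int K(\gamma)-\rho\Big).$$
By Stokes' theorem,
$$d\mathcal A_\rho(\eta,\delta T)=\int\omega(\dot\gamma-TX_K,\eta)-\delta T\Big(\int K(\gamma)-\rho\Big).$$
So the critical points with $T>0$ are solutions of $\dot\gamma=TX_K(\gamma)$ on $\{K=\rho\}$. They correspond to closed orbits of period $2\pi T$.

The kernel of the Hessian at such a point consists of the periodic solutions $(\eta,\delta T)$ of the linearized equation with $dK(\eta)=0$. If the orbit is nondegenerate, this kernel is the line spanned by $(\dot\gamma,0)$.

From now on $\rho=\varepsilon^2/2$. Since $\phi_x$ is symplectic, $\mathcal A_\rho(\Gamma(x,\varepsilon\xi),T)=\varepsilon^2\Phi_\varepsilon(x,\xi,T)$, where
$$\Phi_\varepsilon(x,\xi,T)=\frac12\int\omega_x(\dot\xi,\xi)-T\Big(\int K_\varepsilon(x,\xi)-\frac12\Big).\tag{3}$$
This functional is smooth in all variables, including at $\varepsilon=0$.

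### 2.3 Reduction to a sphere bundle

**Proposition 1.** *Let $V\subset V_d$ be a smooth subbundle invariant under $S^1$ and $B$, with orthogonal complement $V^\perp\subset\mathcal H$. Let $C\subset S(V)$ be a compact invariant set such that, for every $w\in C$ with base point $x$,*
$$b(w)>0\quad\text{and}\quad b(w)\text{ is not an eigenvalue of }B_x|_{V_x^\perp}.\tag{4}$$
*Then for small $|\varepsilon|$ there are $S^1$-invariant functions $F_\varepsilon\colon S(V)\to\mathbb R$, smooth in $(\varepsilon,w)$, with $F_0=b$. For small $\varepsilon>0$, each critical point $w\in C$ of $F_\varepsilon$ determines a loop $\gamma_w$ in $\{K=\varepsilon^2/2\}$, and the following hold.*

- (a) *We have $\dot\gamma_w=T_\varepsilon(w)X_K(\gamma_w)$, where $T_\varepsilon(w)=1/b(w)+O(\varepsilon)$. The loop lies within $O(\varepsilon)$ of the base point of $w$. Both estimates are uniform in $w$.*
- (b) *The map $w\mapsto\gamma_w$ is injective and $S^1$-equivariant.*
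- (c) *If $\gamma_w$ is nondegenerate, then $S^1\cdot w$ is a nondegenerate critical circle of $F_\varepsilon$.*

*If $V=V_1$, then $F_\varepsilon=b+O(\varepsilon^2)$ and $T_\varepsilon=1/b+O(\varepsilon^2)$.*

**Proof.** *Step 1: an auxiliary variable.* For $\xi\in\mathcal X_x$, let $\Pi\xi$ be the $L^2$-orthogonal projection of $p\xi$ to $V_x$, and let $\Pi'\xi=p\xi-\Pi\xi$. For $v\in V_x$ put
$$\Psi_\varepsilon(x,\xi,v,T)=\Phi_\varepsilon(x,\xi,T)+\frac T2\|v-\Pi\xi\|^2 .$$
Use $v-\Pi\xi$ as a coordinate in place of $v$. This shows that, for $T>0$, the critical points of $\Psi_\varepsilon$ are exactly the critical points of $\Phi_\varepsilon$ together with $v=\Pi\xi$. It also shows that the two Hessians have kernels of the same dimension.

Write $v=sw$ with $s>0$ and $w\in S(V)$. We fix $w$, and hence $x$, and solve
$$\partial_\xi\Psi_\varepsilon=0,\qquad\partial_s\Psi_\varepsilon=0,\qquad\partial_T\Psi_\varepsilon=0\tag{5}$$
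for $(\xi,s,T)$.

*Step 2: the $\xi$-equation.* By (1), $\partial_\xi\Psi_\varepsilon(\eta)=\int\omega_x(G_\varepsilon,\eta)$, where
$$G_\varepsilon=\dot\xi-TX_\varepsilon(x,\xi)-TL(sw-\Pi\xi).$$
The annihilator of $\mathcal X_x$ under this pairing consists of the constant loops in $N_x^\omega$. So the first equation in (5) says that $G_\varepsilon=0$ in
$$\mathcal Y_x=L^2(S^1,T_xP)/N_x^\omega .$$
In local trivializations, $G_\varepsilon$ is a smooth map of Hilbert spaces, jointly in all variables. At $\varepsilon=0$ we have
$$G_0=D_T\xi-TsLw,\qquad\text{where } D_T\xi=\dot\xi-TL\Pi'\xi .$$

We claim that $D_T\colon\mathcal X_x\to\mathcal Y_x$ is an isomorphism if $T>0$ and $1/T$ is not an eigenvalue of $B|_{V^\perp}$. The operator respects the splitting into constant and mean-zero loops.

On constants it is $-TL\colon N_x\to T_xP/N_x^\omega$, which is an isomorphism by (1).

On mean-zero loops it is a compact perturbation of the isomorphism $d/dt$, so it suffices to prove injectivity. Suppose $\dot\xi=TL\Pi'\xi$. Applying $\partial^{-1}p$ gives $p\xi=TB\Pi'\xi$, which lies in $V^\perp$. Hence $\Pi'\xi=p\xi=TB\Pi'\xi$, and so $\Pi'\xi=0$. Then $\dot\xi=0$, so $\xi=0$. This proves the claim.

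For such $T$, the unique solution of $G_0=0$ is
$$\xi=Ts\,L\partial^{-1}w .\tag{6}$$
Indeed, this loop has $p\xi=TsBw\in V$, so $\Pi'\xi=0$.

*Step 3: the equations for $s$ and $T$.* Expanding the square gives
$$\Psi_0=\frac12\int\omega_x(\dot\xi,\xi)-\frac T2\|\Pi'\xi\|^2-Ts\langle w,p\xi\rangle+\frac T2(s^2+1).$$
Substituting (6), we obtain
$$\psi(s,T)=-\tfrac12T^2s^2b(w)+\tfrac T2(s^2+1).$$
The point $(s,T)=(1,1/b(w))$ is critical for $\psi$, with value $1/(2b(w))$. At this point $\psi_{ss}=0$ and $\psi_{sT}=-1$, so the Hessian of $\psi$ is invertible.

By (4), $D_{1/b(w)}$ is invertible for $w\in C$, and hence for $w$ in a compact invariant neighbourhood $C'$ of $C$ on which $b>0$. We have therefore found a solution of (5) at $\varepsilon=0$ for each $w\in C'$. The linearization of (5) at this solution is invertible, because its $\xi$-block is $D_T$ and the Schur complement of that block is the Hessian of $\psi$.

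*Step 4: the reduced function.* The implicit function theorem and compactness give solutions $(\xi_\varepsilon(w),s_\varepsilon(w),T_\varepsilon(w))$ of (5) for $w\in C'$ and small $|\varepsilon|$. They are smooth in $(\varepsilon,w)$, and unique in a uniform neighbourhood of the solutions at $\varepsilon=0$. Time translation acts isometrically and preserves $\Psi_\varepsilon$, so uniqueness makes them equivariant.

Let $g_\varepsilon(w)$ be the value of $\Psi_\varepsilon$ at this solution. Then $g_0=1/(2b)$. Choose an invariant cutoff function $\chi$, supported in the interior of $C'$ and equal to $1$ near $C$. Define
$$F_\varepsilon=b+\chi\cdot\Big(\frac1{2g_\varepsilon}-b\Big).$$

Let $w\in C$ be critical for $F_\varepsilon$. It is then critical for $g_\varepsilon$, so by (5) the corresponding point is critical for $\Psi_\varepsilon$ in all variables, including $x$. By Step 1 and §2.2, the loop $\gamma_w=\Gamma(x,\varepsilon\xi_\varepsilon(w))$ lies on $\{K=\varepsilon^2/2\}$ and satisfies (a).

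The loop $\gamma_w$ determines $(x,\xi)$, and hence $w=\Pi\xi/\|\Pi\xi\|$. This gives (b).

For (c), take a vector in the kernel of $\operatorname{Hess}g_\varepsilon$ and lift it to the graph of the solution map. With respect to $\operatorname{Hess}\Psi_\varepsilon$, the lift is orthogonal to the graph by assumption. Differentiating (5) shows that it is also orthogonal to the $(\xi,s,T)$-directions. So it lies in the kernel of $\operatorname{Hess}\Psi_\varepsilon$, which is one-dimensional if $\gamma_w$ is nondegenerate.

Finally, $\Psi_{-\varepsilon}(x,-\xi,-v,T)=\Psi_\varepsilon(x,\xi,v,T)$. If $V=V_1$, then $-w$ is the time translate of $w$ by $\pi$. Uniqueness and invariance now show that $g_\varepsilon$ and $T_\varepsilon$ are even in $\varepsilon$. This proves the last assertion. ∎

Let $\ell(w)\le d$ be the order of the stabilizer of $w$. By (b), $\gamma_w$ is the $\ell(w)$-fold cover of an orbit of minimal period $2\pi T_\varepsilon(w)/\ell(w)$. Together with (a) and (b), this gives the following.

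**Counting rule.** *Suppose critical points $w,w'$ give the same geometric orbit. Then their base points are $O(\varepsilon)$ apart, and*
$$\ell(w)\,b(w)=\ell(w')\,b(w')+O(\varepsilon).\tag{7}$$
*This holds even if they come from two different bundles $V$. If they come from the same reduction and $\ell(w)=\ell(w')$, then they lie on the same critical circle.*

The **standard reduction with threshold $a>0$** is the choice
$$d>\lambda_*/a,\qquad V=V_d,\qquad C=\{b\ge a\}.$$
It satisfies (4), because the eigenvalues of $B$ on $V_d^\perp$ are at most $\lambda_*/(d+1)<a$.

## 3. Proof of Theorem A

Suppose $\lambda_*>0$. Take $V=V_1$ and $C=\{b\ge\frac34\lambda_*\}$. The eigenvalues of $B$ on $V_1^\perp$ are at most $\lambda_*/2$, so Proposition 1 applies.

Let $w$ be a maximum point of $F_\varepsilon$, with base point $x$. Since $\max b=\lambda_*$ and $F_\varepsilon=b+O(\varepsilon^2)$, we have
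$$\lambda_*\ge\lambda_1(x)\ge b(w)\ge\lambda_*-O(\varepsilon^2).$$
In particular $w\in C$. The circle acts freely on $S(V_1)$, so $\gamma_w$ gives an orbit of minimal period
$$2\pi T_\varepsilon(w)=2\pi/\lambda_*+O(\varepsilon^2).$$
This orbit lies on $\{K=\varepsilon^2/2\}$, within $O(\varepsilon)$ of $x$. Since every small $\varepsilon>0$ is allowed, the first assertion follows.

Now suppose $M$ is coisotropic, so that $Y=0$. Assume there are closed orbits of period at most $\tau$ on levels $\varepsilon_j^2/2\to0$. By iterating them, we may assume their periods lie in $[\tau/2,\tau]$.

Their speed and their distance from $M$ are $O(\varepsilon_j)$. So they have the form $\phi_{x_j}(\varepsilon_j\xi_j)$, where the $\xi_j$ are uniformly bounded and solve $\dot\xi_j=X_{\varepsilon_j}(x_j,\xi_j)$. A subsequence converges to a periodic solution of $\dot\xi=L_x\xi$ with $|p\xi|=1$.

Since $p\dot\xi=Yp\xi=0$, the vector $p\xi$ is constant. Hence $\dot\xi=Lp\xi$ is a nonzero constant, which contradicts periodicity. ∎

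## 4. Topological tools

The circle acts on the closed manifold $S(V)$ with finite stabilizers. So, for the invariant subsets used below, rational equivariant cohomology is the cohomology of the quotient. Let $F$ be a smooth invariant function on $S(V)$. We use four standard facts.

**(T1) Lusternik–Schnirelmann theory** (cf. [FR]). Let $Z=\{F\ge\alpha\}$, where $\alpha$ is a regular value. If some product of $k$ classes of positive degree in $H^*(Z/S^1)$ is nonzero, then $F$ has at least $k+1$ critical circles in $Z$.

**(T2) Morse theory** [Wa, §4]. Let $\alpha<\beta$ be regular values, and suppose all critical circles between them are nondegenerate. Then
$$\dim H_\mu\big(\{F\ge\alpha\}/S^1,\{F\ge\beta\}/S^1\big)$$
is at most the number of these circles at which $\operatorname{Hess}F$ has exactly $\mu$ positive eigenvalues. Indeed, each such circle attaches the quotient of a $\mu$-disc by a finite cyclic group. Moreover, invariant functions whose critical set consists of nondegenerate circles are $C^\infty$-dense among invariant functions.

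**(T3) Borel's localization inequality** [Br, Ch. III, §10]. If a circle $G$ acts on a finite $G$-CW pair $(Z,Z')$, then
$$\dim H_*(Z,Z')\ge\dim H_*(Z^G,Z'^G).$$

**(T4) Weighted projective bundles.** If $V$ has complex rank $k$, then $H^*(S(V)/S^1)$ is a free module over the cohomology of the base, with basis $1,u,\dots,u^{k-1}$. Here $u$ is the generator of $H^2(BS^1)$. This follows from the Gysin sequence: the equivariant Euler class of $V$ is a polynomial of degree $k$ in $u$, whose leading coefficient is the nonzero product of the weights.

## 5. Proof of Theorem B

*Step 1: the first Fourier mode.* On the projective bundle $\mathbb P(N\otimes\mathbb C)$, define
$$f([z])=\langle Az,z\rangle/|z|^2 .$$
Because $r(x)$ is constant, the positive eigenspaces of $A$ span a subbundle $E$ of rank $r$. Where $f>0$, shrinking the component of $z$ orthogonal to $E$ does not decrease $f$. So $\{f>0\}$ deformation retracts onto $\mathbb P(E)$, as does $\{f\ge c\}$ for $0<c<\min\lambda_r$.

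For $c>0$, let $R(c)$ be the rank of
$$H_*(\{f\ge c\})\to H_*(\{f>0\}).$$
The function $R$ is nonincreasing. By (T4) it equals $r\operatorname{SB}(M)$ for small $c$, and it vanishes for $c>\lambda_*$. Let $c_1,\dots,c_q$ be its distinct jump points, and put $n_i=R(c_i^-)-R(c_i^+)$. Then
$$\sum_i n_i=r\operatorname{SB}(M).$$
If $0<\alpha<c_i<\beta$, the exact sequence of the pair gives
$$\dim H_*(\{f\ge\alpha\},\{f\ge\beta\})\ge R(\alpha)-R(\beta)\ge n_i .\tag{8}$$

*Step 2: common periods.* Partition $\{1,\dots,q\}$ into classes, putting $i$ and $j$ in the same class when $c_i/c_j\in\mathbb Q$. For each class $\mathcal C$, choose $\theta_{\mathcal C}>0$ such that
$$c_i=k_i\theta_{\mathcal C}\quad\text{with }k_i\in\mathbb N,\qquad\text{for all } i\in\mathcal C .$$
Within a class, the integers $k_i$ are distinct.

Use the standard reduction with a threshold $a<\min_{\mathcal C}\theta_{\mathcal C}$. Then $k_i\le\lambda_*/a<d$.

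The numbers $\ell\theta_{\mathcal C}$ are distinct for distinct pairs $(\ell,\mathcal C)$. By Sard's theorem, we can therefore choose regular values $\alpha_{\mathcal C},\beta_{\mathcal C}$ of $b$, with $a<\alpha_{\mathcal C}<\theta_{\mathcal C}<\beta_{\mathcal C}$, such that
$$\text{the intervals }[\ell\alpha_{\mathcal C},\ell\beta_{\mathcal C}],\text{ for all }\mathcal C\text{ and }1\le\ell\le d,\text{ are pairwise disjoint.}\tag{9}$$

*Step 3: the second symmetry.* Let another circle $G$ act on $V_d$ by multiplying all Fourier coefficients by the same unit complex number. This action commutes with time translation, and it preserves $b$ by (2). It need not preserve $F_\varepsilon$.

A point $[w]\in S(V_d)/S^1$ is $G$-fixed precisely when $w$ has only one nonzero Fourier mode, since distinct modes have distinct weights under time translation. So the fixed set is a disjoint union of $d$ copies of $\mathbb P(N\otimes\mathbb C)$. On the $k$-th copy, $b=f/k$.

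Fix a class $\mathcal C$, and write $\alpha=\alpha_{\mathcal C}$ and $\beta=\beta_{\mathcal C}$. The sets $\{b\ge\alpha\}$ and $\{b\ge\beta\}$ are compact smooth $(S^1\times G)$-manifolds with boundary. Their quotients by $S^1$ form a finite $G$-CW pair. By (T3) and (8),
$$
\begin{aligned}
\dim H_*\big(\{b\ge\alpha\}/S^1,\{b\ge\beta\}/S^1\big)
&\ge\sum_{k=1}^d\dim H_*(\{f\ge k\alpha\},\{f\ge k\beta\})\\
&\ge\sum_{i\in\mathcal C}n_i .
\end{aligned}\tag{10}
$$

*Step 4: counting.* For small $\varepsilon$, the values $\alpha$ and $\beta$ remain regular for all $F_{\varepsilon'}$ with $0\le\varepsilon'\le\varepsilon$. The corresponding pairs of superlevel sets are equivariantly isotopic. So the lower bound $\sum_{i\in\mathcal C}n_i$ in (10) also holds with $F_\varepsilon$ in place of $b$.

Critical points of $F_\varepsilon$ with values in $[\alpha,\beta]$ lie in $C$, and give closed orbits of period less than $\tau:=2\pi/a$. By hypothesis and Proposition 1(c), their circles are nondegenerate. By (T2), there are at least $\sum_{i\in\mathcal C}n_i$ of them. Summing over the classes gives at least $r\operatorname{SB}(M)$ critical circles.

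Suppose two of these circles give the same geometric orbit. For small $\varepsilon$, (7) and (9) force them to have the same class and the same $\ell$. By the counting rule they coincide. ∎

**Sharpness.** On $\mathbb{CP}^m\times\mathbb C^r$ take
$$K(x,z)=\frac{\frac12\sum_j a_j|z_j|^2}{1+\mu(x)},\qquad \mu=\sum_{i=1}^m e_i\mu_i .$$
Here $a_j,e_i>0$, and the functions $\mu_i\ge0$ generate the standard $2\pi$-periodic torus action on $\mathbb{CP}^m$. The level $\{K=\rho\}$ is also a regular level of $\frac12\sum a_j|z_j|^2-\rho\mu$.

For generic $a_j,e_i$ and all but countably many $\rho$, the numbers $a_j,\rho e_i$ are linearly independent over $\mathbb Q$. The closed orbits are then exactly the one-dimensional orbits of the torus $T^{m+r}$ in the level. There are $r(m+1)=r\operatorname{SB}(\mathbb{CP}^m)$ of them, and all their iterates are nondegenerate.

## 6. Proof of Theorem C

**Part 1.** Use the standard reduction with a small threshold $a$, and choose a regular value $\alpha\in(a,a+a^2)$ of $b$. Take $x_0$ with $\Lambda(x_0)=\Lambda_*$. Let $W\subset V_{x_0}$ be spanned by the eigenvectors of $B_{x_0}$ with eigenvalue greater than $\alpha$. Its complex dimension is
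$$\nu=\#\{(j,k):\lambda_j(x_0)/k>\alpha\}\ \ge\ \Lambda_*/\alpha-n .\tag{11}$$

If an invariant function $F$ is $C^1$-close to $b$, then $\alpha$ is a regular value of $F$ and $S(W)\subset\{F>\alpha\}$. Restricting to $S(W)$ and applying (T4) over a point, we get
$$u^{\nu-1}\ne0\quad\text{in }H^{2\nu-2}(\{F\ge\alpha\}/S^1).\tag{12}$$
By (T1), $F_\varepsilon$ has at least $\nu$ critical circles in $C$ when $\varepsilon$ is small.

A point $w$ has only modes divisible by $\ell(w)$, so $b(w)\le\lambda_*/\ell(w)$. Hence $\ell(w)\le\lambda_*/a$ on $C$. By the counting rule, each geometric orbit accounts for at most $\lambda_*/a$ critical circles. Therefore
$$\operatorname{Per}(K)\ge\frac a{\lambda_*}\Big(\frac{\Lambda_*}\alpha-n\Big).$$
Letting $a\to0$ proves part 1.

**Part 2.** Given a band, let $V_x$ be the sum of the eigenspaces of $B_x$ with eigenvalues in $I_x$. These eigenvalues vary continuously and are separated from the rest of the spectrum. So spectral projection shows that $V$ is a smooth subbundle of some $V_d$, of complex rank $|J|$.

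Since $b(w)\in I_x$ for $w\in S(V_x)$, condition (4) holds with $C=S(V)$. By (T1) and (T4), $F_\varepsilon$ has at least $\operatorname{CL}(M)+|J|$ critical circles.

It remains to show that, for small $\varepsilon$, all the circles obtained from the given bands yield distinct orbits. Suppose instead that two different circles give the same orbit along a sequence $\varepsilon\to0$. Pass to a subsequence along which their bands $J,J'$ and their stabilizer orders $\ell,\ell'$ are fixed, and chosen points on them converge. The limits $w,w'$ are critical points of $b$ on the respective sphere bundles. By the counting rule they lie over the same $x$, and $\ell b(w)=\ell'b(w')$.

The vector $w$ is an eigenvector of $B_x$ fixed by $\mathbb Z/\ell$. Hence $b(w)=\lambda_j(x)/k_j$ for some $j\in J$ with $\ell\mid k_j$. Then $k'=k_j\ell'/\ell$ is an integer, and
$$\lambda_j(x)/k'=b(w')\in I'_x ,$$
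where $I'_x$ is the interval of the second band. By the definition of a band, $j\in J'$, so the two bands are the same. The definition then gives $k'=k_j$, so $\ell=\ell'$. By the counting rule the two circles coincide, a contradiction.

Finally, let $M$ be symplectic and $n\ge2$. If $r\ge2$, then $\Lambda_*>\lambda_*$, and part 1 gives two orbits. If $r=1$, then $J=\{1\}$ with $k_1=1$ is a band and $\operatorname{CL}(M)\ge1$, so part 2 gives two orbits. ∎

## 7. Proof of Theorem D

Keep $a$, $\alpha$ and $\nu$ as in the proof of part 1 of Theorem C. Let $\Sigma_\alpha\subset M$ be the compact set of points $x$ such that

- $\Lambda(x)\ge\Lambda_*-2n\alpha$, and
- $b$ has a critical point over $x$ with value at least $\alpha$.

**Lemma 2.** *Let $U$ be a neighbourhood of $\Sigma_\alpha$. Every invariant smooth function $F$ sufficiently $C^2$-close to $b$ has a critical point in $\{F\ge\alpha\}$ with base point in $U$.*

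**Proof.** Suppose first that all critical circles of $F$ are nondegenerate. By (12) and (T2), one of them lies in $\{F\ge\alpha\}$ and has $2\nu-2$ positive Hessian eigenvalues. Counting the direction along the circle, it has at least $2\nu-1$ nonnegative eigenvalues.

This last property passes to limits. By the density statement in (T2), every invariant $F$ close to $b$ therefore has a critical point in $\{F\ge\alpha\}$ with at least $2\nu-1$ nonnegative Hessian eigenvalues.

As $F\to b$ in $C^2$, any limit $w$ of such points is a critical point of $b$ with the same property, and has value $c\ge\alpha$. It suffices to show that its base point $x$ lies in $\Sigma_\alpha$.

Let $\nu'$ be the number of eigenvalues of $B_x$ that are at least $c$, counted with complex multiplicity. Then $\nu'\le\Lambda(x)/c\le\Lambda(x)/\alpha$.

The Hessian of $b$ at $w$ is negative definite on the span of the eigenvectors in $V_x$ with eigenvalue less than $c$. This subspace has codimension $\dim M+2\nu'-1$ in $T_wS(V)$. Hence
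$$2\nu-1\le\dim M+2\nu'-1 .$$
Using (11), we obtain
$$\Lambda(x)\ge\alpha\nu'\ge\alpha(\nu-n)\ge\Lambda_*-2n\alpha .\qquad∎$$

**Condition (G) implies $\operatorname{Per}(K)=\infty$.** Let $\Lambda(x)=\Lambda_*$. By (G), every positive eigenvalue $\lambda_j(x)/k$ of $B_x$ has complex multiplicity one. Any corresponding unit eigenvector in $V_x$ extends to a smooth local section of unit eigenvectors, along which $b=\lambda_j/k$. Since $d\lambda_j(x)\neq0$, this eigenvector is not critical for $b$.

So $b$ has no critical point of positive value over $x$. Consequently
$$\max_{\Sigma_\alpha}\Lambda<\Lambda_* .$$
On the other hand, $\Lambda\ge\Lambda_*-2n\alpha$ on $\Sigma_\alpha$. We can therefore choose $\alpha_1>\alpha_2>\cdots$ successively, each with its own standard reduction, so that the sets $\Sigma_{\alpha_i}$ are pairwise disjoint.

Fix $k$, and choose neighbourhoods $U_1,\dots,U_k$ of the first $k$ of these sets, with disjoint closures. By Lemma 2 and Proposition 1, for every small $\varepsilon$ and every $i\le k$ there is a closed orbit on $\{K=\varepsilon^2/2\}$ within $O(\varepsilon)$ of $U_i$. These orbits are distinct, and their periods are bounded independently of $\varepsilon$. Thus $\operatorname{Per}(K)\ge k$ for every $k$.

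**Stability.** For fixed $k$, this argument uses only $k$ reductions. Let $Q'$ be a normal Hessian close to $Q$, and identify $(N,Q')$ with $(N,Q)$ by a bundle isometry close to the identity. The inequalities $d>\lambda_*/a$ persist, and the $k$ functions $b$ associated with $Q'$ are $C^2$-close to those of $Q$.

Lemma 2 therefore applies, for small $\varepsilon$, to the reduced functions of any $K'$ with Hessian $Q'$. Hence $\operatorname{Per}(K')\ge k$. So the last assertion of the theorem follows once we know that (G) is dense.

**Genericity.** Let $M$ be symplectic, with $\dim M>0$ and $r\ge2$.

The set $\{\Lambda=\Lambda_*\}$ depends upper semicontinuously on $Q$. So it is an open condition that, on this set, the frequencies are distinct and have nonzero differentials. For each rational $t$, it is also an open condition that $\lambda_i\ne t\lambda_j$ on this set for all $i\ne j$. Hence (G) defines a $G_\delta$ set.

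To prove density, take $N=TM^\omega$, so that $Y=L|_N$. Put
$$H=(-Y^2)^{1/2},\qquad \mathsf J=YH^{-1},\qquad h=Q(H^{-1}\cdot,\cdot)=\omega(\mathsf J\cdot,\cdot).$$
Then $H$ is a positive Hermitian endomorphism of the Hermitian bundle $(N,\mathsf J,h)$. Any other positive Hermitian $H'$ defines a normal Hessian $h(H'\cdot,\cdot)$, whose linearized vector field on $N$ is $\mathsf JH'$. Its frequencies are the eigenvalues of $H'$, and $\Lambda=\operatorname{tr}_{\mathbb C}H'$.

We make three arbitrarily small changes to $H$.

1. Choose a maximum point $x_0$ of $\Lambda$. Add a small positive multiple of $\kappa\cdot\mathrm{id}$, where the function $\kappa$ has its unique maximum at $x_0$. Now $x_0$ is the only maximum point of $\Lambda$.
2. Add a traceless Hermitian term so that the eigenvalues at $x_0$ have pairwise irrational ratios. This is possible because, among $r$-tuples with a given positive sum, each relation $\lambda_i=t\lambda_j$ is nowhere dense.
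3. Add $\sum_j g_j\pi_j$, where the $\pi_j$ are the eigenprojections, which are now smooth near $x_0$. Choose the functions $g_j$ supported near $x_0$, with $g_j(x_0)=0$, $\sum_jg_j=0$, and $d(\lambda_j+g_j)(x_0)\ne0$ for all $j$. This is possible because $r\ge2$ and $\dim M>0$.

The last two changes do not alter $\Lambda$. So the resulting Hessian satisfies (G). ∎
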